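\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}

\title[Projective manifolds with no periodic homeomorphisms]
{Blow-ups of projective manifolds with no periodic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension at least four with
$b_1(X)=0$. We prove that a finite sequence of blow-ups turns $X$ into a variety
whose only homeomorphism of finite order is the identity. The same holds for
every closed manifold with the integral cohomology ring of that variety. In
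particular, there are rational fourfolds which are not homotopy equivalent to any
smooth projective variety defined over $\RR$. The proof lifts a hypothetical
action of $\ZZ/p$ to the line bundles of the exceptional divisors, and uses
rational curves to control the weights of the lifts at the fixed points.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Let $X$ be a smooth complex projective variety, and call a closed manifold
\emph{asymmetric} if the identity is its only homeomorphism of finite order. We
ask whether $X$ has a smooth birational model whose underlying manifold is
asymmetric. The familiar varieties are not asymmetric. For example, if some
deformation of $X$ is defined over $\RR$, as happens for complete intersections,
toric varieties and flag varieties, then complex conjugation gives an involution.

Asymmetric manifolds have been studied since the early seventies. The first
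constructions, such as those of Conner, Raymond and Weinberger \cite{CRW} and of
Schultz \cite{Sc}, depend on the fundamental group. Raymond and Schultz
\cite[p.~260]{BH} asked for a simply connected example, and for a precise sense
in which symmetry is exceptional. Puppe \cite{P1,P2} found simply connected
$6$-manifolds with no orientation preserving action of a nontrivial finite group,
but Olbermann \cite{Ol} showed that they carry involutions modelled on complex
conjugation. The examples of Kreck \cite{Kr}, in their corrected form, are not
smoothable; see \cite[\S2]{BK} for an account. On the algebraic side, Kharlamov
and Kulikov \cite{KK} and Catanese \cite{Ca} found surfaces which cannot be
deformed to real ones, again by means of large fundamental groups. As far as we
know, it has remained open whether a simply connected projective manifold can be
asymmetric, or even whether it can fail to be homeomorphic to a real variety.

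We show that such manifolds exist in every simply connected birational class of
dimension at least four. Cohomology has integer coefficients unless we say
otherwise.

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n\geq4$ with
$b_1(X)=0$. There is a composition $Y\to X$ of blow-ups with smooth centres such
that every closed topological manifold whose cohomology ring is isomorphic to
$H^*(Y)$ is asymmetric.
\end{theorem}

The construction is essentially local. Let $X$ be a smooth manifold with a complex
structure near a point $o$. By a \emph{modification} of $X$ we mean a composition
of blow-ups along compact connected complex submanifolds lying over $o$.

\begin{theorem}\label{local}
Let $X$ be a closed connected oriented smooth manifold of dimension $2n\geq8$,
with a complex structure near $o\in X$. Suppose that $b_1(X)=0$ and that
\begin{equation}\label{hyp}
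x\cdot H^2(X)\neq0\quad\text{for every nonzero }x\in H^2(X).
\end{equation}
Then there is a modification $Y\to X$ such that every closed topological manifold
whose cohomology ring is isomorphic to $H^*(Y)$ is asymmetric.
\end{theorem}

\begin{corollary}\label{rational}
For every $n\geq4$ there are infinitely many pairwise non-homeomorphic smooth
rational projective varieties of dimension $n$ which are asymmetric. None of them
is homotopy equivalent to the complex locus of a smooth projective variety over
$\RR$, or to a compact complex manifold with a nontrivial automorphism of finite
order.
\end{corollary}

\begin{corollary}\label{kahler}
Every compact K\"ahler manifold of dimension $n\geq4$ with $H_1(X)=0$ is
bimeromorphic to an asymmetric K\"ahler manifold.
\end{corollary}

Theorem \ref{main} is false for $n\leq2$; for surfaces, note that every closed
simply connected $4$-manifold has periodic homeomorphisms \cite{Ed}. We prove
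nothing for $n=3$, or when $b_1(X)>0$.

We view lifts of actions as in the approach of Mundet i Riera \cite{M1} to the lifting
theorem of Hattori and Yoshida \cite{HY}. There, a lift of an action to a line
bundle is a lift of its Chern class to equivariant cohomology. It is described by
a moment map, and one adjusts the available choices until an obstruction, the
monodromy, vanishes. Our argument resembles this, for the group $\ZZ/p$ (lifts of finite
group actions are also used in \cite{M2}). The analogue of the moment map is a weight
function on the fixed set. Our obstruction $\phi$ measures whether the quadratic
relations among exceptional classes hold for their lifts, and we make it vanish by
changing the lifts by characters.

The idea that an action deforms the cohomology ring, so that a rigid ring forbids
actions, is due to Puppe \cite{P1,P2}. The idea of recording geometric data in the
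cohomology ring by blowing up, with abelian varieties as a source of such data, is
taken from Voisin \cite{Vo}. Two points need new arguments. Rigidity has to be
produced by blow-ups alone, since surgery is not available. It also has to survive
the presence of $H^*(X)$, over which we have no control.

Section 2 contains the facts on equivariant cohomology which we use, and section 3
those on blow-ups and rational curves. We construct $Y$ in section 4 and study the
automorphisms of $H^*(Y)$ in section 5. Section 6 defines $\phi$ and proves its
vanishing. The theorems and corollaries are deduced in section 7.

\section{Equivariant cohomology}

Let $p$ be a prime and let $k$ be the field with $p$ elements. Let $G=\ZZ/p$ act
continuously, preserving the orientation, on a closed connected oriented
topological manifold $M$ of dimension $2n$ with $H^1(M)=0$. Write
$H^*(BG)=\ZZ[t]/(pt)$, with $\deg t=2$, and let $\iota:M\to M_G$ be the inclusion
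of a fibre of the Borel construction. We use the spectral sequence
$$E_2^{i,j}=H^i(G;H^j(M))\Longrightarrow H^{i+j}_G(M).$$
Its top row gives an $H^*(BG)$-linear map $\int:H_G^{2n+j}(M)\to H^j(BG)$, which
for $j=0$ sends $\xi$ to $\int_M\iota^*\xi$.

Let $K^q$ be the kernel of $\iota^*$ in $H^q_G(M)$. By the transfer, $pK^q=0$. The
column $i=1$ receives no differentials, so there is a homomorphism
$$\sigma:K^q\to E_\infty^{1,q-1}\subset H^1(G;H^{q-1}(M)).$$
It satisfies $\sigma(\xi\zeta)=\sigma(\xi)\,\iota^*\zeta$ for $\zeta$ of even
degree.

\begin{lemma}\label{lifts}
\begin{enumerate}
\item Every invariant class in $H^2(M)$ lifts to $H^2_G(M)$, and two lifts differ
by a multiple of $t$.
\item If $\xi\in K^4$ and $\sigma(\xi)=0$, then $\xi\in tH^2_G(M)$.
\item Let $\xi\in K^4$ and $\xi'\in K^{2n-2}$. If $\sigma(\xi)=0$ or
$\sigma(\xi')=0$, then $\int\xi\xi'=0$.
\end{enumerate}
\end{lemma}

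\begin{proof}
The row $j=1$ vanishes and $H^3(G;\ZZ)=0$, which gives (1). In (2), $\xi$ has
filtration at least $2$. We have $E_2^{2,2}=t\cdot H^2(M)^G$, $E_2^{3,1}=0$ and
$E_2^{4,0}=kt^2$, so (2) follows from (1). In (3), $\xi\xi'$ has filtration at
least $3$, so its image in $E_\infty^{2,2n}$ is zero.
\end{proof}

On the fixed set $M^G$ we use \v Cech cohomology.

\begin{lemma}\label{fixed}
Suppose that the action is not trivial.
\begin{enumerate}
\item $H^{2n}(M^G)=0$.
\item The restriction $H^q_G(M)\to H^q(M^G\times BG)$ is injective for $q>2n$.
\item A lift of $x\in H^2(M)$ restricts to $x|_{M^G}+\nu t$, for a locally
constant function $\nu:M^G\to k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By duality $H^{2n}(M^G)=H_0(M,M\setminus M^G)=0$. The relative group
$H^q_G(M,M^G)$ is the compactly supported cohomology of the $2n$-manifold
$(M\setminus M^G)/G$, whence (2). Part (3) is the K\"unneth formula, since
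$H^1(M^G)$ is torsion free.
\end{proof}

We call $\nu$ the \emph{weight} of the lift. It is the character by which $G$ acts
on the fibres of the corresponding line bundle.

\section{Blow-ups and rational curves}

Until section 7, $X$ is as in Theorem \ref{local}.

\subsection{Exceptional classes}
Let $Y\to X$ be a modification. The pullbacks to $Y$ of the classes of the
successive exceptional divisors will be called \emph{exceptional classes}. They
form a basis of a lattice $L(Y)$, and the blow-up formula gives
$$H^2(Y)=H^2(X)\oplus L(Y),\qquad H^{2n-2}(Y)=H_2(Y)=H_2(X)\oplus L(Y)^*.$$
We have $L(Y)\cdot H^{>0}(X)=0$, and each centre $Z$ adds a copy of $H^1(Z)$ to
$H^3$. The fibre over $o$ is a connected projective divisor. The classes of the
curves in it generate $L(Y)^*$, and some element of $L(Y)$ is positive on all of
them.

The blow-up of a point gives an exceptional class $e$ and the class $\ell$ of a
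line in the exceptional divisor. They satisfy $e\cdot\ell=-1$ and
$e^{n-1}=\pm\ell$, and the product of $e$ with any class pulled back from below is
zero.

Let $Y'\to X$ be a modification, and take finitely many disjoint smooth connected
curves $C\subset Y'$ over $o$. Blow up each $C$, and then blow up a line in one
fibre of its exceptional divisor. We say that the curves are \emph{probes} of the
resulting manifold $Y$. Let $E_C,E'_C$ be the two exceptional classes attached to
$C$, and let $f_C,f'_C\in L(Y)^*$ be the corresponding elements of the dual basis.
Let $u_C\in H^4(Y)$ be the pullback of the class of a fibre over $C$.

Classes attached to different probes have product zero. For $x\in H^2(Y')$,
\begin{equation}\label{deg4}
xE_C=(x\cdot C)u_C,\qquad xE'_C=0,\qquad E_C^2E'_C=0.
\end{equation}
Since $n\geq4$, the blow-up formula also gives
\begin{equation}\label{H4}
H^4(Y)=H^4(Y')\oplus\bigoplus_C\langle u_C,\;E_C^2,\;E_CE'_C,\;E_C'^{\,2}\rangle,
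\end{equation}
where the four classes are linearly independent. The normal bundle of the line has
degree $n-4$. Writing $N_C$ for the normal bundle of $C$, we get
\begin{equation}\label{curves}
\begin{gathered}
E_C^{n-1}=\pm[C]\pm(\deg N_C)f_C,\\
E_C'^{\,n-1}=\pm f_C\pm(n-4)f'_C,\qquad E_CE_C'^{\,n-2}=\pm f'_C.
\end{gathered}
\end{equation}
Finally, $E_C\cdot H^3(Y;\QQ)$ has dimension twice the genus of $C$.

\subsection{Very free curves}
Let $W$ be a smooth projective rational variety of dimension at least $3$. For
$a\geq1$, a map $f:\PP^1\to W$ is \emph{$a$-free} if $f^*TW$ is a sum of line
bundles of degree at least $a$. It is \emph{very free} if it is $1$-free. We need
the following standard facts \cite[II.3, II.7 and IV.3.9]{Ko}.
\begin{enumerate}
\item[(a)] A general deformation of a very free curve is an embedding, and misses
any given closed subset of codimension at least $2$. An $a$-free curve can be
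deformed to pass through $a+1$ general points.
\item[(b)] An $a$-free curve and a very free curve can be deformed so as to meet,
and their union can then be smoothed to an $a$-free curve.
\item[(c)] To any rational curve one can attach very free curves so that the union
can be smoothed to a very free curve.
\end{enumerate}

\begin{lemma}\label{free}
Let $W$ be obtained from a smooth projective toric variety of dimension at least
$3$ by blow-ups with smooth centres.
\begin{enumerate}
\item The classes of very free curves form a semigroup which generates $H_2(W)$.
\item There is a finite generating set $\mathcal G_W$ of $H_2(W)$ with the
following property. Blow up three general points of $W$, and let
$\ell_1,\ell_2,\ell_3$ be the classes of lines over them. Then
$c-\sum_{j\in I}\ell_j$ is the class of a very free curve for every
$c\in\mathcal G_W$ and every $I\subset\{1,2,3\}$.
\end{enumerate}
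\end{lemma}

\begin{proof}
Rational curves generate $H_2$ of a smooth projective toric variety. This property
passes to blow-ups, because rational curves lift and the new homology is generated
by a line. So (1) follows from (b) and (c).

Composing a very free curve with a map of degree $5$ gives a $5$-free curve. By
(b), the classes of $5$-free curves therefore generate $H_2(W)$; choose
$\mathcal G_W$ among them. By (a), each $c\in\mathcal G_W$ contains an embedded
$5$-free curve $f$ passing through exactly those of the three points $q_j$ with
$j\in I$. Along its strict transform, the tangent bundle of the blow-up contains
$f^*TW(-\sum_{j\in I}q_j)$ as a subsheaf of full rank. Hence the strict transform
is very free.
\end{proof}

\section{The choice of the centres}

\subsection{An obstruction to complex conjugation}
Let $Y\to X$ be a modification. Take $h\in L(Y)\otimes\RR$ and classes
$a_{jl}\in L(Y)\otimes\CC$, for $j,l\in\{1,2\}$, with $\overline{a_{jl}}=a_{lj}$.
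They define a Hermitian form on $H^3(Y;\CC)^2$,
$$Q_Y(\gamma,\gamma')=\sqrt{-1}\sum_{j,l}\int_Ya_{jl}\,h^{n-4}\,\gamma_j\,
\overline{\gamma'_l}.$$
If we blow up a curve, or a centre with $b_1=0$, and pull back $h$ and $a_{jl}$,
the rank of the form does not change. Indeed, any new classes in $H^3$ are
annihilated by the $a_{jl}$.

\begin{lemma}\label{odd}
There is a modification $X_0\to X$, whose exceptional divisor has simple normal
crossings, and there are classes $h,a_{jl}$ such that $Q_{X_0}$ has odd rank.
\end{lemma}

\begin{proof}
Let $A=(\CC/\ZZ[\sqrt{-1}])^2$. The space $H^{1,1}(A)$ is spanned by classes of
divisors. The variety $A\times\PP^{n-4}$ is birational to a hypersurface in the
exceptional divisor of the blow-up of $o$. By embedded resolution \cite{Hi}, there
is a modification in which the strict transform $Z$ of this hypersurface is smooth
and has simple normal crossings with the exceptional divisor. The Albanese map
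$Z\to A$ is surjective and induces an isomorphism on $H^1$.

Blowing up a general very ample divisor of $Z$ does not change $Z$ and preserves
normal crossings. It creates an exceptional class whose restriction to $Z$ is the
class of that divisor. After finitely many such steps we reach a modification
$X_1$ with classes $h$ and $a_{jl}$ which restrict on $Z$ to an ample class and to
the pullbacks of $\sqrt{-1}\,dz_j\wedge d\bar z_l$.

Let $X_2$ be the blow-up of $X_1$ along $Z$, which has codimension $2$. Then
$Q_{X_2}$ is the orthogonal sum of $Q_{X_1}$ and a nonzero multiple of the form
$$q(\gamma,\gamma')=\sum_{j,l}\int_Adz_j\wedge d\bar z_l\wedge\gamma_j\wedge
\overline{\gamma'_l}\qquad\text{on }H^1(A;\CC)^2.$$
The subspaces $(H^{1,0})^2$ and $(H^{0,1})^2$ are orthogonal for $q$. On the first,
$$q(\gamma,\gamma')=-\int_A\Big(\sum_jdz_j\wedge\gamma_j\Big)\wedge
\overline{\Big(\sum_ldz_l\wedge\gamma'_l\Big)},$$
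which has rank $1$. On the second, put $\gamma_j=\sum_lw_{jl}\,d\bar z_l$. Then
$q(\gamma,\gamma)$ is a nonzero constant times
$|w_{12}|^2+|w_{21}|^2-2\operatorname{Re}(w_{11}\overline{w_{22}})$, which has rank
$4$. So the ranks of $Q_{X_1}$ and $Q_{X_2}$ differ by $5$, and one of $X_1,X_2$
serves as $X_0$.
\end{proof}

\subsection{Towers}
Take local coordinates $z_1,\dots,z_n$ at a point of a complex manifold, and write
$H_j$ for the successive strict transforms of $\{z_j=0\}$. Blow up the point,
getting a divisor $D_1$. Then, for $j=1,\dots,n-1$, blow up $D_j\cap H_j$, getting
a divisor $D_{j+1}$. We call this sequence of toric blow-ups a \emph{tower}. Let
$\beta_1,\dots,\beta_n$ be its exceptional classes. Note that
$\int\beta_1^n=\pm1$.

\begin{lemma}\label{tower}
The exceptional classes of a tower satisfy
\begin{equation}\label{towerrel}
(\beta_j-\beta_{j+1})(\beta_1+\beta_{j+1})=0\quad(1\leq j<n),\qquad
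\beta_1\beta_n=0.
\end{equation}
Over any field, the only common zero of these $n$ quadratic polynomials is the
origin.
\end{lemma}

\begin{proof}
At the end of the process, $D_j\cap H_j=\emptyset$ for $j<n$. By induction,
$D_j\cap H_j\cap\dots\cap H_n$ is empty when $D_j$ is created, so also
$D_n\cap H_n=\emptyset$. For $j<n$ the class of $D_j$ is $\beta_j-\beta_{j+1}$, and
near the exceptional divisor the class of $H_j$ is $-\beta_1-\beta_{j+1}$. The
classes of $D_n$ and $H_n$ are $\beta_n$ and $-\beta_1$. This gives
\eqref{towerrel}.

At a common zero, $\beta_{j+1}\in\{\beta_j,-\beta_1\}$ for every $j$. So every
$\beta_j$ equals $\pm\beta_1$, and the last equation gives $\beta_1=0$.
\end{proof}

\subsection{The manifold $Y$}
Let $r=b_2(X)+3$. For a component $W$ of the exceptional divisor of a
modification, let $V_W\subset L^*\otimes\QQ$ be the span of the classes of curves
in $W$, and let $d_W=\dim V_W$. A \emph{full family} in $W$ is a set of $d_W+r+1$
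smooth curves in $W$, any $d_W$ of which have linearly independent classes.

All the curves below are chosen one at a time, each disjoint from the previous
ones. This is possible because every component has dimension at least $3$.

\smallskip
\emph{Step 1.} Take $X_0$ from Lemma \ref{odd}, and blow up a point lying on
exactly one component of its exceptional divisor. Keep the name $X_0$, and call the
new component $W_*$. In every other component $W$ choose a full family of general
complete intersection curves, in such a way that all these curves have distinct
positive genera.

Such families exist. By the Hodge index theorem, the map $H\mapsto H^{n-2}$ from
divisor classes to curve classes of $W$ has invertible differential at ample
classes. So complete intersection classes are Zariski dense in $V_W$, and the genus
can be made large by multiplying $H$.

Suppose that $N$ curves have been chosen. Let $b$ be the minimal number of
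generators of $H^3(X_0)$ plus twice the sum of their genera, and let $b_0$ be the
minimal number of generators of $H^2(X_0)$. Put
$$s=b+1,\qquad b'=b_0+2N+2(s+r+2),$$
$$\delta=b+b'+1,$$
and fix an integer $m>n\delta^2+\delta$.

\smallskip
\emph{Step 2.} Blow up $s$ points $o_1,\dots,o_s$ of $W_*$ which lie on no other
component. On the divisor over each $o_i$ choose $m$ points outside $W_*$. At each
of them build a tower, using coordinates in which that divisor is $\{z_n=0\}$.

\smallskip
\emph{Step 3.} For every pair of components over some $o_i$ which meet, blow up a
point of their intersection, using distinct points for distinct pairs. The strict
transforms of the components created in Step 2 will be called \emph{walls}. Lemma
\ref{free} applies to them.

\smallskip
\emph{Step 4.} On each wall $W$ blow up three general points, as in Lemma
\ref{free}(2). Call the resulting manifold $Y'$. For every $c\in\mathcal G_W$ and
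$I\subset\{1,2,3\}$, choose a smooth rational curve of class
$c-\sum_{j\in I}\ell_j$ in the strict transform of $W$. If the same class of
$H_2(Y')$ occurs several times, keep only one curve.

\smallskip
\emph{Step 5.} In each component $W$ of the exceptional divisor of $Y'$ which has
no full family yet, choose a full family of general very free curves. Do this so
that, for each new curve $C$, the number $|\deg N_C|$ differs from that of every
other rational curve chosen.

This is possible for the following reason. By Lemma \ref{free}(1), the very free
classes do not lie in a finite union of affine hyperplanes of $V_W$. The degree
$\deg N_C=c_1(Y')\cdot C-2$ is an affine function of $[C]$. It is not constant on
$V_W$, since $W$ contains a line on which $c_1(Y')$ has degree $n-1$.

\smallskip
Let $Y$ be obtained from $Y'$ by taking as probes the curves of Steps 1, 4 and 5.
Let $L_i\subset L(Y)$ be spanned by the exceptional classes whose centres lie over
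$o_i$, including those attached to probes. We regard $L_i^*$ as the subgroup of
$L(Y)^*$ spanned by the corresponding elements of the dual basis.

\begin{lemma}\label{summary}
\begin{enumerate}
\item $H^2(Y)=J\oplus L_1\oplus\dots\oplus L_s$, where $J$ is generated by at most
$b'$ elements. The group $H^3(Y)$ is generated by at most $b$ elements.
\item $L_i\cdot H^3(Y)=0$, and $L_i\cdot L_j=0$ for $i\neq j$.
\item The image of the product map $S^{n-1}L_i\to H^{2n-2}(Y)$ is $L_i^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be spanned by $H^2(X_0)$ and the classes attached to the probes of Step 1
and to those in $W_*$. There are at most $s+r+2$ probes in $W_*$, because its strict
transform is $\PP^{n-1}$ blown up at $s$ points. Among the centres blown up after
$X_0$, only the probes of Step 1 have $H^1\neq0$, and they miss the fibres over the
$o_i$. Elements of $L_i$ are supported over the point $o_i\in X_0$. This proves (1)
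and (2).

A product of $n-1$ elements of $L_i$ maps to zero in $H_2(X_0)$. By \eqref{deg4}
and (2) it also pairs to zero with all the other exceptional classes outside $L_i$.
So it lies in $L_i^*$. Conversely, $L_i^*$ is generated by the following classes
over $o_i$: the elements of the sets $\mathcal G_W$, the lines of Step 4, and the
classes $f_C,f'_C$. The elements of $\mathcal G_W$ are classes of probes. So all
these generators lie in the image, by \eqref{curves} and $e^{n-1}=\pm\ell$.
\end{proof}

\section{The action on cohomology}

\begin{lemma}\label{auto}
Every automorphism $g$ of the graded ring $H^*(Y)$ is the identity on $L(Y)$ and on
$H^{2n}(Y)$.
\end{lemma}

\begin{proof}
We use rational coefficients until the last paragraph. Put $B=H^2(X)$, $L'=L(Y')$
and $\Pi_C=\langle E_C,E'_C\rangle$. By \eqref{hyp}, no nonzero element of $B$
annihilates $B$. For $y\in H^2(Y)$ let $\rk y=\dim\,yH^2(Y)$.

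\emph{The probes are permuted.} Write $y=x+x'+\sum y_C$, with $x\in B$, $x'\in L'$
and $y_C\in\Pi_C$. If $x'\neq0$, then $x'$ is nonzero on some $V_W$, and hence on
more than $r$ curves $C$ of the full family in $W$. For these curves the products
$yE_C$ are nonzero and lie in different summands of \eqref{H4}. Thus $\rk y>r$. On
the other hand, elements of $B$ and of each $\Pi_C$ have rank at most $r$. So the
classes of rank at most $r$ span
$$U=B\oplus\bigoplus_C\Pi_C,$$
and $g$ preserves $U$.

By \eqref{H4}, the product of two nonzero elements of $\Pi_C$ is nonzero. Hence the
annihilator in $U$ of any subset of $U$ is the sum of a subspace of $B$ and some of
the planes $\Pi_C$. The plane $\Pi_C$ is such an annihilator, so $g\Pi_C$ is one
too. Therefore $g\Pi_C$ is either some $\Pi_{C'}$ or a subspace of $B$. The second
case cannot occur: any subspace $P\subset B$ satisfies $PH^2(Y)=PU$, whereas $u_C$
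lies in $\Pi_CH^2(Y)$ and not in $\Pi_CU$. So $g\Pi_C=\Pi_{C'}$, for a permutation
$C\mapsto C'$ of the probes.

The multiples of $E'_C$ are the elements $y\in\Pi_C$ with $yH^2(Y)=yU$. By
\eqref{deg4} and \eqref{curves}, the multiples of $E_C$ are the elements
$y\in\Pi_C$ with $y^2E_C'^{\,n-3}=0$. These classes are primitive, so
$$gE_C=\pm E_{C'},\qquad gE'_C=\pm E'_{C'}.$$
Moreover $g$ preserves $B$, which is the annihilator of all the $\Pi_C$ in $U$. It
preserves $H^2(Y')$, which is the annihilator of all the $E'_C$. And it preserves
$L'$, which is the annihilator of $B$ in $H^2(Y')$. By section 3.1, the curves $C$
and $C'$ have the same genus and satisfy $|\deg N_C|=|\deg N_{C'}|$, and
\begin{equation}\label{classes}
gx\cdot C'=\pm\,x\cdot C\qquad\text{for all }x\in L',
\end{equation}
with a sign independent of $x$.

\emph{The action on $L'$ is trivial.} By the choices in Steps 1 and 5, $C'=C$ for
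every member $C$ of a full family. By \eqref{classes}, its class is an eigenvector
of the transpose of $g|_{L'}$, with eigenvalue $\pm1$. A full family contains a
basis of $V_W$ and a further vector with no zero coordinate in that basis. So the
transpose acts on $V_W$ as a scalar. If two components meet, they share a curve,
so their scalars agree. The exceptional divisor is connected and the $V_W$ span the
dual of $L'$. Hence $g|_{L'}$ is a scalar $\eta=\pm1$.

Since $L'$ contains a class with nonzero $n$-th power, $g$ acts on $H^{2n}(Y)$ as
$\eta^n$. The classes $h$ and $a_{jl}$ lie in $L'\otimes\CC$, so
$$Q_Y(g\gamma,g\gamma')=\eta^{n-3}\eta^n\,Q_Y(\gamma,\gamma')
=\eta\,Q_Y(\gamma,\gamma').$$
If $\eta=-1$, then $Q_Y$ has signature zero and hence even rank. But $Q_Y$ has the
same rank as $Q_{X_0}$, which is odd. So $\eta=1$, and $g$ is the identity on
$H^{2n}(Y)$.

\emph{The remaining classes.} Now \eqref{classes} gives $[C']=\pm[C]$, and the sign
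is positive because both curves are effective. Distinct rational probes have
distinct classes, so $C'=C$ for all probes. We have $E_CE_C'^{\,n-1}\neq0$. We also
have $xE_C^{n-1}\neq0$ for some $x\in L'$, and $E_C'^{\,n}\neq0$ if $n$ is odd. In
either parity of $n$, it follows that $g$ fixes $E_C$ and $E'_C$.

Finally, we return to integer coefficients. For $x\in L(Y)$, the class $gx-x$ is
torsion, so it lies in $H^2(X)$. The automorphism $g$ preserves $H^2(X)$, and $x$
annihilates $H^2(X)$. Hence so does $gx-x$, and \eqref{hyp} gives $gx=x$.
\end{proof}

\section{The obstruction map $\phi$}

Let $M$ be a closed topological manifold with an identification $H^*(M)=H^*(Y)$ of
graded rings. It is then connected, orientable and of dimension $2n$. Let
$G=\ZZ/p$ act on $M$. By Lemma \ref{auto}, section 2 applies and $G$ fixes $L(Y)$
pointwise.

Using Lemma \ref{lifts}(1), choose a homomorphism
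$$L_1\oplus\dots\oplus L_s\to H^2_G(M),\qquad x\mapsto\tilde x,$$
with $\iota^*\tilde x=x$. In this section a \emph{polynomial} is a homogeneous
element of the symmetric algebra of $L_1\oplus\dots\oplus L_s$, and a
\emph{relation} is a polynomial whose value in $H^*(M)$ is zero. Substituting the
lifts in a polynomial $P$ gives a class $\tilde P\in H^*_G(M)$. For $P$ of degree
$n+1$ define $\Lambda(P)\in k$ by
$$\int\tilde P=\Lambda(P)\,t.$$

\begin{lemma}\label{square}
If $\rho,\rho'$ are quadratic relations and $P$ has degree $n-3$, then
$\Lambda(\rho\rho'P)=0$.
\end{lemma}

\begin{proof}
Since $n\geq4$, Lemma \ref{summary}(2) gives $P\cdot H^3(M)=0$. So
$\sigma(\tilde\rho'\tilde P)=\sigma(\tilde\rho')P=0$, and Lemma \ref{lifts}(3)
applies.
\end{proof}

If $x,x'\in L_i$ and $y,y'\in L_j$ with $i\neq j$, then $xx'yy'=(xy)(x'y')$ is a
product of two relations. Therefore
\begin{equation}\label{cross}
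\Lambda(qP)=0\qquad\text{for }q\in S^2L_i,\ P\in S^{n-1}L_j,\ i\neq j.
\end{equation}

\begin{lemma}\label{good}
There is an index $i$ such that $\Lambda(\rho\kappa)=0$ for all relations
$\rho\in S^2L_i$ and $\kappa\in S^{n-1}L_i$.
\end{lemma}

\begin{proof}
Otherwise choose, for each $i$, relations $\rho_i,\kappa_i$ with
$\Lambda(\rho_i\kappa_i)\neq0$. By \eqref{cross}, the matrix
$(\Lambda(\rho_i\kappa_j))$ is diagonal, hence invertible. By Lemma
\ref{lifts}(3), the $s=b+1$ classes $\sigma(\tilde\rho_i)$ are then linearly
independent over $k$. But they lie in $H^1(G;H^3(M))$. Since $G$ is cyclic, this is
a subquotient of $H^3(M)$, so it has dimension at most $b$.
\end{proof}

Fix such an $i$. From now on all walls, towers and probes lie over $o_i$. Let $R$ be
the group of relations in $S^2L_i$. By Lemmas \ref{summary}(3) and \ref{good}, there
is a bilinear map
$$\phi:R\times L_i^*\to k,\qquad\phi(\rho,c)=\Lambda(\rho P),$$
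where $P\in S^{n-1}L_i$ is any polynomial with value $c$.

We are free to change the lifts by any $\mu\in\Hom(L_i,k)$, replacing $\tilde x$ by
$\tilde x+\mu(x)t$. Expanding $\tilde\rho\tilde P$ to first order in $t$, we see that
this does not affect Lemma \ref{good}, and that it replaces $\phi(\rho,c)$ by
\begin{equation}\label{change}
\phi(\rho,c)+\rho(\mu,c).
\end{equation}
Here $\rho(\mu,c)$ is linear in $\rho$ and equals $\mu(x)(y\cdot c)+\mu(y)(x\cdot c)$
for $\rho=xy$. We also write $\rho(c)$ for the value of the polynomial $\rho$ at $c$.

Let $\Gamma_2\subset\Gamma_3\subset\Gamma_4\subset L_i$ be spanned by the exceptional
classes created up to the end of Steps 2, 3 and 4 respectively. Thus
$\Gamma_4=L_i\cap L(Y')$. Put $R_j=R\cap S^2\Gamma_j$. For $c\in L_i^*$ let
$c^\perp=\{x\in\Gamma_4\mid x\cdot c=0\}$.

\begin{lemma}\label{probe}
Let $\rho\in R_4$.
\begin{enumerate}
\item If $\ell$ is the line over a point of Step 4 and $\rho\in S^2(\ell^\perp)$, then
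$\phi(\rho,\ell)=0$.
\item For every probe $C$ we have $\phi(\rho,f_C)=\phi(\rho,f'_C)=0$.
\item If $c$ is the class of a probe, then $\phi(\cdot,c):R_4\to k$ extends to a
homomorphism $\lambda_c:S^2\Gamma_4\to k$ which vanishes on $S^2(c^\perp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a class $v\in L_i$ annihilates $x,y\in\Gamma_4$. Then
$\Lambda(xyv^2P)=0$ for all $P$ of degree $n-3$, by Lemma \ref{square}.

For (1) take $v=e$, the exceptional class of the point, and use $e^{n-1}=\pm\ell$. For
(2) take $v=E'_C$, which annihilates $\Gamma_4$. By \eqref{curves}, both $f_C$ and
$f'_C$ are values of polynomials divisible by $E_C'^{\,2}$.

For (3) let $c=[C]$ and put $\lambda_c(q)=\pm\Lambda(qE_C^{n-1})$. By \eqref{curves}
and (2), this extends $\phi(\cdot,c)$ for the right choice of sign. It vanishes on
$S^2(c^\perp)$ because $v=E_C$ annihilates $c^\perp$.
\end{proof}

The next lemma is a cohomological version of the fact that an automorphism of $\PP^1$
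with three fixed points is trivial.

\begin{lemma}\label{wall}
For each wall $W$ there is $\mu_W\in\Hom(L_i,k)$ such that
$$\phi(\rho,c)+\rho(\mu_W,c)=0\qquad\text{for all }\rho\in R_3,\ c\in H_2(W).$$
\end{lemma}

\begin{proof}
Let $e_j$ and $\ell_j$, for $j=1,2,3$, be the classes of the three points chosen on
$W$. For $x\in\ell_1^\perp$ the polynomial $e_1x$ is a relation. Choose $\mu_W$ with
$\mu_W(x)=\phi(e_1x,\ell_1)$ for all such $x$. Change the lifts by $\mu_W$. By
\eqref{change}, we now have
\begin{equation}\label{normal}
\phi(e_1x,\ell_1)=0\qquad\text{for }x\in\ell_1^\perp,
\end{equation}
and we must prove that $\phi(\rho,c)=0$ for $\rho\in R_3$ and $c\in\mathcal G_W$.

Let $c'$ be one of $c-\ell_2$, $c-\ell_3$ and $c-\ell_2-\ell_3$. Both $c'$ and
$c'-\ell_1$ are classes of probes. Put $\lambda=\lambda_{c'-\ell_1}$. For
$x\in\ell_1^\perp$, \eqref{normal} gives $\lambda(e_1x)=\phi(e_1x,c')$. This vanishes
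when $x\cdot c'=0$, by Lemma \ref{probe}(3), since also $e_1\cdot c'=0$. One of
$e_2,e_3$ has degree $1$ on $c'$. So there is $\alpha\in k$ such that
$$\lambda(e_1x)=\alpha\,(x\cdot c')\qquad\text{for }x\in\ell_1^\perp.$$

For $x,y\in\ell_1^\perp$, the classes $x-(x\cdot c')e_1$ and $y-(y\cdot c')e_1$ lie in
$(c'-\ell_1)^\perp$, so $\lambda$ vanishes on their product. Expanding,
$$\lambda(xy)=\theta_{c'}\,(x\cdot c')(y\cdot c'),\qquad
\theta_{c'}=2\alpha-\lambda(e_1^2).$$
With Lemma \ref{probe}(1) we obtain
\begin{equation}\label{theta}
\phi(\rho,c')=\theta_{c'}\,\rho(c')\qquad
\text{for all }\rho\in R_4\cap S^2(\ell_1^\perp).
\end{equation}

Now apply $\phi(e_2e_3,\cdot)$ to the identity
$$(c-\ell_2-\ell_3)+c=(c-\ell_2)+(c-\ell_3).$$
Both terms on the right give zero, by \eqref{theta}. The term $c$ gives zero by Lemma
\ref{probe}(3), since $c$ is the class of a probe and $e_2,e_3\in c^\perp$. The first
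term gives $\theta_{c-\ell_2-\ell_3}$, which is therefore zero. So
$\phi(\rho,c-\ell_2-\ell_3)=0$ for every $\rho\in R_3$. By Lemma \ref{probe}(1), this
means that $\phi(\rho,c)=0$.
\end{proof}

\begin{lemma}\label{vanish}
The lifts can be chosen so that $\phi(\rho,c)=0$ for all $\rho\in R_2$ and all
$c\in L_i^*$.
\end{lemma}

\begin{proof}
Suppose that in Step 3 a common point of $W$ and $W'$ was blown up, with classes $e$
and $\ell$. Then $\ell$ is represented by a line in either wall. For $x\in\Gamma_2$,
Lemma \ref{wall} applied to the relation $ex$ gives
$$\mu_W(x)=\phi(ex,\ell)=\mu_{W'}(x).$$
The fibre over $o_i$ is connected, so all the $\mu_W$ agree on $\Gamma_2$. Change the
lifts by one of them. Then, for $\rho\in R_2$, the map $\phi(\rho,\cdot)$ vanishes on
$H_2(W)$ for every wall $W$. By Lemma \ref{probe} it also vanishes on the lines of
Step 4 and on all the $f_C,f'_C$. These classes generate $L_i^*$.
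\end{proof}

The relations in $R_2$ need not hold for the lifts, because of the cohomology of $X$.
However, the failure is bounded independently of $m$.

\begin{lemma}\label{bounded}
With the lifts of Lemma \ref{vanish}, the $k$-vector space
$\mathcal Z=\{\tilde\rho\mid\rho\in R_2\}\subset K^4$ has dimension at most $\delta$.
\end{lemma}

\begin{proof}
The image $\sigma(\mathcal Z)$ has dimension at most $b$. Suppose that $\rho\in R_2$
and $\sigma(\tilde\rho)=0$. By Lemma \ref{lifts}(2), $\tilde\rho=t\xi$ for some
$\xi\in H^2_G(M)$. For every $j$ and every $P\in S^{n-1}L_j$ we have, in $k$,
$$\int_M\iota^*\xi\cdot P=\Lambda(\rho P)=0.$$
This follows from Lemma \ref{vanish} if $j=i$, and from \eqref{cross} otherwise. By
Lemma \ref{summary}(3), the component of $\iota^*\xi$ in each $L_j$ is divisible by
$p$. Since $pt=0$, we may alter $\xi$ so that $\iota^*\xi\in J$. The classes $\xi$ with
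this property form a group generated by at most $b'+1$ elements. Hence
$\dim\mathcal Z\leq b+b'+1=\delta$.
\end{proof}

\section{Proofs of the results}

\subsection{Proof of Theorem \ref{local}}
Take the manifold $Y$ of section 4. Suppose that a closed manifold $M$ with the
cohomology ring of $Y$ has a nontrivial homeomorphism of finite order. Then
$G=\ZZ/p$ acts nontrivially on $M$ for some prime $p$. Take $i$ as in Lemma \ref{good}
and the lifts as in Lemma \ref{vanish}.

Let $T_1,\dots,T_m\subset\Gamma_2$ be the lattices spanned by the exceptional classes
of the towers over $o_i$. Let $v_j\in T_j$ be the first exceptional class of the $j$-th
tower. We have $T_jT_l=0$ for $j\neq l$, and $\int v_j^n=\pm1$.

At each fixed point, the weights of the lifts define an element
$\nu\in\Hom(\Gamma_2,k)$. This divides $M^G$ into finitely many open and closed sets
$F_\nu$. At a point of $F_\nu$, the class $\tilde\rho$ restricts to $\rho(\nu)t^2$ for
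every $\rho\in R_2$.

Consider the classes $\tilde\rho$, where $\rho$ runs over the relations
\eqref{towerrel} of all $m$ towers. By Lemma \ref{bounded}, their span has a basis
coming from a set $I$ of at most $\delta$ towers. Let $x_1,\dots,x_a$ be a basis of
$\bigoplus_{j\in I}T_j$, so that $a\leq n\delta$.

Suppose that $F_\nu\neq\emptyset$ and that $\nu$ is nonzero on some $T_j$. By Lemma
\ref{tower}, some relation $\rho$ of that tower has $\rho(\nu)\neq0$. Then the same is
true for a relation of one of the towers in $I$. Hence
\begin{equation}\label{unit}
\nu(x_l)\neq0\qquad\text{for some }l\in\{1,\dots,a\}.
\end{equation}

For $j\notin I$ the products $\tilde x_l\tilde v_j$ lie in $\mathcal Z$. So the
conditions
$$\tilde x_l\cdot\sum_{j\notin I}c_j\tilde v_j=0\qquad(l=1,\dots,a)$$
amount to at most $n\delta^2$ linear equations over $k$, in at least
$m-\delta>n\delta^2$ unknowns. Choose a solution in integers $c_j$, with some $c_{j_0}$
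not divisible by $p$. Put
$$y=\sum_{j\notin I}c_jv_j,\qquad
\Omega=\tilde y\,\tilde v_{j_0}^{\,n-1}\in H^{2n}_G(M).$$
Then $\int\Omega=\pm c_{j_0}$, so $\int t^{n+1}\Omega\neq0$.

We claim that $t^{n+1}\Omega$ restricts to zero on each nonempty $F_\nu\times BG$. If
$\nu$ vanishes on all the $T_j$, then by Lemma \ref{fixed}(3) the restriction of
$\Omega$ is pulled back from $H^{2n}(F_\nu)$. This group is zero by Lemma
\ref{fixed}(1). Otherwise take $l$ as in \eqref{unit}. On $F_\nu\times BG$ we have
$(x_l+\nu(x_l)t)\,\tilde y=0$, and therefore
$$\nu(x_l)^{n+1}t^{n+1}\tilde y=(-x_l)^{n+1}\tilde y=0.$$
Since $\nu(x_l)$ is invertible in $k$, the claim follows.

By Lemma \ref{fixed}(2), $t^{n+1}\Omega=0$. This contradicts
$\int t^{n+1}\Omega\neq0$. \qed

\subsection{Proof of Theorem \ref{main}}
Let $S\subset X$ be a smooth surface cut out by $n-2$ very ample divisors. Let $X'$ be
the blow-up of $X$ along $S$, with exceptional class $E$. Then $b_1(X')=0$. We check
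\eqref{hyp} for $X'$.

If $x\in H^2(X')$ is not torsion, its product with an ample class is nonzero by the hard
Lefschetz theorem. If $x$ is a nonzero torsion class, then it comes from $X$, and
$x|_S\neq0$ by the Lefschetz hyperplane theorem. The blow-up formula then gives
$xE\neq0$. So Theorem \ref{local} applies to $X'$. All the centres are algebraic by
Chow's theorem. \qed

\subsection{Proof of Corollary \ref{rational}}
Apply Theorem \ref{local} to $\PP^n$. The integer $m$ in section 4 can be taken as large
as we wish, and $b_2(Y)\geq m$. This gives infinitely many homeomorphism types. The
complex locus of a real variety has a nontrivial involution, given by conjugation. So
neither it, nor a compact complex manifold with a nontrivial automorphism of finite
order, can have the cohomology ring of $Y$. \qed

\subsection{Proof of Corollary \ref{kahler}}
Since $H_1(X)=0$, the group $H^2(X)$ is torsion free. So \eqref{hyp} follows from the
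hard Lefschetz theorem, and Theorem \ref{local} applies. Blow-ups of compact K\"ahler
manifolds along submanifolds are K\"ahler. \qed

\end{document}
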